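\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\Q}{\mathcal Q}
\newcommand{\F}{\mathcal F}
\newcommand{\ee}{\mathfrak e}
\newcommand{\ve}{\varepsilon}
\newcommand{\EV}{\boldsymbol{E_V}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Asymptotic stability of Gross--Pitaevskii vortices]{Asymptotic stability of Gross--Pitaevskii vortices for equivariant perturbations in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
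The Gross--Pitaevskii equation in the plane has a stationary vortex of each nonzero degree. The linearized flow around a vortex has no spectral gap and has a resonance at zero. We prove that vortices of every degree are asymptotically stable, locally in space and up to a phase, under all equivariant perturbations of small renormalized energy. No spatial decay, extra regularity or spectral assumption is required. We also show that the perturbation satisfies an integrated local energy decay estimate and that, on average in time, its energy leaves the sound cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}
We study the \emph{Gross--Pitaevskii equation}
\begin{equation}\label{GP}
i\partial_t\psi+\Delta\psi+(1-|\psi|^2)\psi=0,\qquad (t,x)\in\R\times\R^2,
\end{equation}
with $|\psi|\to1$ at spatial infinity. It is the basic model of a superfluid or a Bose--Einstein condensate. Its characteristic stationary solutions are the \emph{vortices}. In polar coordinates $(r,\vartheta)$, the vortex of degree $n\geq1$ is $V=\rho(r)e^{in\vartheta}$, where $\rho$ is the increasing solution of
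\begin{equation}\label{profile}
\rho''+\frac{\rho'}r-\frac{n^2}{r^2}\rho+(1-\rho^2)\rho=0,\qquad \rho(0)=0,\quad \rho(\infty)=1.
\end{equation}
Negative degrees are obtained by a reflection. From now on $n\geq 1$ is fixed.

\medskip
The asymptotic stability of vortices is a well-known open problem; see for instance the introduction of \cite{BGS}. The natural first case is that of \emph{equivariant} solutions, $\psi=w(t,r)e^{in\vartheta}$. For $n=1$, the linearized flow in this class was analyzed in \cite{CGP1,LSS}. Our aim is to treat the nonlinear equation, for every degree and for data in the energy space.

\medskip
The Ginzburg--Landau energy of $V$ is infinite. As in \cite{LM,GPS}, we factor out the vortex and write $\psi=Vz$, with $z=z(t,r)$. Set
\[
\mu=r\rho^2,\qquad \nu=\frac{\mu'}{\mu}=\frac1r+\frac{2\rho'}{\rho},\qquad \D f=\frac1\mu(\mu f_r)_r,\qquad \eta=|z|^2-1.
\]
Then \eqref{GP} reads
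\begin{equation}\label{eq:z}
iz_t+\D z=\rho^2\eta z .
\end{equation}
This equation conserves the \emph{renormalized energy} $\E$, which we introduce together with its local version:
\begin{equation}\label{energy}
\ee=|z_r|^2+\frac12\rho^2\eta^2,\qquad \E[\psi]=\int_0^\infty\ee\,\mu\,dr,\qquad \E_L=\int_0^L\ee\,\mu\,dr .
\end{equation}
Up to a factor $\pi$, $\E[\psi]$ is the difference between the Ginzburg--Landau energies of $\psi$ and $V$. It vanishes exactly on the orbit $\{e^{i\gamma}V:\gamma\in\R\}$. The equivariant energy space is
\[
\EV=\left\{\psi=Vz~\big|~z\in H^1_{loc}(0,\infty),\ \E[\psi]<\infty\right\}.
\]
Let $H^k_n$ denote the space of equivariant functions in $H^k(\R^2)$. Then $V+H^1_n\subset\EV$, and $\E[V+v]\lesssim\|v\|_{H^1}^2$ when $v$ is small. The space $\EV$ is larger than $V+H^1_n$, since the phase of $z$ need not have a limit at infinity.

\medskip
Linearizing \eqref{eq:z} at $z=1$, with perturbation $a+ib$, gives
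\begin{equation}\label{lin}
a_t=-\D b,\qquad b_t=\D a-2\rho^2a .
\end{equation}
At infinity the dispersion relation is $\omega^2=\xi^2(\xi^2+2)$. There is no spectral gap, and long waves travel at the sound speed $\sqrt2$. Moreover, the phase invariance produces the zero resonance $(a,b)=(0,1)$.

\subsection{Main results}
We write $B_L=\{|x|<L\}$. We begin with orbital stability, which is elementary in the equivariant class. For $n=1$ it is known without symmetry \cite{GPS}.

\begin{thm}\label{thm:orb}
For each $\psi^{in}\in\EV$, equation \eqref{GP} has a unique solution $\psi\in\psi^{in}+C(\R;H^1_n)$ with $\psi(0)=\psi^{in}$, and $\E[\psi(t)]$ is constant. Moreover, there is $\delta_0>0$ such that, if
\begin{equation}\label{delta}
\delta:=\E[\psi^{in}]^{1/2}\leq\delta_0,
\end{equation}
then there is $\gamma\in C^1(\R)$ for which $\ve(t):=e^{-i\gamma(t)}\psi(t)-V$ satisfies, for all $t\in\R$ and $L\geq2$,
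\begin{equation}\label{OS}
\|\ve(t)\|_{H^1(B_L)}^2+\|\ve(t)\|^2_{L^\infty(B_L)}\leq C_L\,\E_L(t)\leq C_L\delta^2 .
\end{equation}
\end{thm}

Our main result says that the perturbation disperses.

\begin{thm}[Asymptotic stability]\label{thm:main}
For each $n\geq1$ there are $\delta_*\in(0,\delta_0]$ and $C>0$ such that the following holds for every $\psi^{in}\in\EV$ with $\delta\leq\delta_*$.
\begin{enumerate}
\item \emph{Integrated local energy decay.}
\begin{equation}\label{LED}
\sup_{A\geq1}\frac1A\int_\R\E_A(t)\,dt+\int_\R\dot\gamma(t)^2\,dt\leq C\delta^2 .
\end{equation}
\item \emph{Convergence to the vortex.} As $t\to\pm\infty$, one has $\dot\gamma(t)\to0$ and
\begin{equation}\label{conv}
e^{-i\gamma(t)}\psi(t)\longrightarrow V
\end{equation}
weakly in $H^1_{loc}(\R^2)$, strongly in $H^s_{loc}(\R^2)$ for all $s<1$, and uniformly on compact subsets of $\R^2\setminus\{0\}$. In addition, $|\psi(t)|^2-|V|^2\to0$ in $L^q(\R^2)$ for all $2<q<\infty$.
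\item \emph{Decay inside the sound cone.} For each $0<c<\sqrt2$,
\begin{equation}\label{cone}
\int_{|t|\geq1}\E_{c|t|}(t)\,\frac{dt}{|t|}\leq C_c\,\delta^2 .
\end{equation}
\end{enumerate}
\end{thm}

Since $\E$ is conserved, convergence in the global energy would force $\psi$ to be a vortex. Some localization in space is therefore unavoidable.

\medskip
We point out what is not proved. In the strong $H^1_{loc}$ norm we obtain the time-integrated decay given by \eqref{OS} and \eqref{LED}, but not a limit as $t\to\infty$. We give no rate in \eqref{conv}, and we do not claim that $\gamma(t)$ converges. Finally, equivariance is used in an essential way. For $n\geq2$ the vortex is not a local minimizer outside this class \cite{Mi}. For $n=1$, the case of general perturbations is left open.

\subsection{Previous results}
We group the related works in three lines: vortices, other solutions with nonzero background, and virial methods.

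\medskip
The profile $\rho$ was studied by Herv\'e and Herv\'e \cite{HH} and by Chen, Elliott and Qi \cite{CEQ}. The Hessian of the energy at $V$ was analyzed by Mironescu \cite{Mi} and by del Pino, Felmer and Kowalczyk \cite{dPFK}, and the linearized dynamics by Weinstein and Xin \cite{WX}. B\'ethuel and Smets \cite{BS} solved the Cauchy problem with nonzero degree at infinity. Gravejat, Pacherie and Smets \cite{GPS} proved the orbital stability of the degree one vortex.

The works closest to Theorem \ref{thm:main} are those of Collot, Germain and Pacherie \cite{CGP1} and of L\"uhrmann, Schlag and Shahshahani \cite{LSS}. Both concern the \emph{linearized} equation for $n=1$ in the equivariant class, and develop its distorted Fourier transform. The first obtains dispersive estimates, and the second exhibits a growth of the $L^2$ norm caused by the resonance. We know of no earlier nonlinear asymptotic stability result for a vortex of \eqref{GP}. For relativistic models, see the linear theory of Palacios and Pusateri \cite{PP} and the recent asymptotic stability theorem for the abelian Yang--Mills--Higgs vortex \cite{LPPSS}.

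\medskip
In one dimension, dark and black solitons are asymptotically stable in the energy space, by results of B\'ethuel, Gravejat and Smets \cite{BGS} and of Gravejat and Smets \cite{GS}. See \cite{Ber} for other nonlinearities and \cite{HM} for an approach by direct virial estimates. In three dimensions, small perturbations of the constant solution scatter under localization or angular regularity assumptions \cite{GNT,GHN}.

\medskip
Virial estimates for a dual problem go back to Martel \cite{Ma}. The virial approach to kinks is due to Kowalczyk, Martel and Mu\~noz \cite{KMM}; see also \cite{KMMV}. Our starting point is the work of Maul\'en and Mu\~noz \cite{MM} on the kink of the fourth order $\phi^4$ model, whose dispersion relation is also $\omega^2=\xi^2(\xi^2+2)$. They first use a virial functional at a large scale, which controls the solution up to a local term. They then estimate this term in a dual problem. The dual operator has better positivity, and the shift of the kink, although linear in the perturbation, has no effect on it at leading order. A different way to close a first virial estimate is through linear estimates that rest on the absence of embedded eigenvalues. This is the virial--Kato method of Cuccagna, Maeda and their coauthors \cite{BCDM,CDM}.

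\subsection{Idea of proofs}
We follow the two steps of \cite{MM}, with the phase $\gamma$ in the role of the shift.

\medskip
Outside the core we write $z=Re^{i\Theta}$. The linear equation for $\sqrt r\,\Theta$ involves, at infinity, the operator $-\partial_r^2-\frac1{4r^2}$. This is the critical two-dimensional potential, and it has the wrong sign for a Morawetz estimate \cite{Mo} with bounded weight. We pass instead to the dual variables
\[
u=\Theta_r,\qquad N=\frac1{\sqrt r}\int_0^r\eta\,\mu\,ds .
\]
To leading order at infinity they satisfy
\[
N_t=-2\sqrt r\,u,\qquad N_{tt}+\mathcal K(\mathcal K+2)N=0,\qquad \mathcal K=-\partial_r^2+\frac3{4r^2}.
\]
This is a fourth order wave equation like the one in \cite{MM}, and its potential is repulsive. The functional $\int\varphi\sqrt r\,uN_r$ obeys an exact nonlinear identity, which extends the one-dimensional momentum identity used in \cite{BGS}. Its cubic terms are of short range, because $|\eta|\lesssim\delta r^{-1/2}$. After adding a virial functional for the core, we obtain
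\begin{equation}\label{intro1}
\int\E_A\,dt\leq C_1A\delta^2+C_1\int\ell\,dt,
\end{equation}
where $\ell$ is a local squared $L^2$ norm of $\ve$. The constant $C_1$ does not depend on $A$.

\medskip
The second step bounds $\ell$. The velocity $\dot\gamma$ is linear in $\ve$, but it disappears from the dual system for $(a,b_r)$. Since $\rho$ is not explicit, we do not look for a second positive virial form, as is done in \cite{MM}. We prove that the dual system has no time-harmonic solution of finite energy, by a sign argument of the type used in \cite{CGP2}. By compactness this gives, for each $\sigma>0$, a scale $B$ such that
\begin{equation}\label{intro2}
\int\ell\,dt\leq3\sigma\int\E_B\,dt+C_\sigma\delta^2 .
\end{equation}
Taking $\sigma$ small and $A=B$ closes the estimates. No resolvent expansion at the zero resonance is needed.

\subsection*{Organization of this paper}
Section \ref{sec:pre} collects preliminary facts, and Section \ref{sec:orb} proves Theorem \ref{thm:orb}. Estimates \eqref{intro1} and \eqref{intro2} are proved in Sections \ref{sec:first} and \ref{sec:dual}. Section \ref{sec:end} completes the proof of Theorem \ref{thm:main}. The Cauchy problem is treated in the appendix.

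\section{Preliminaries}\label{sec:pre}

Constants may depend on $n$ without mention. Unless another variable is shown, $\int$ stands for $\int_0^\infty dr$. We fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{The vortex profile}
We use the following facts from \cite{HH,CEQ}. One has $0<\rho<1$ and $\rho'>0$ on $(0,\infty)$. Near the origin, $\rho/r^n$ is a smooth positive function of $r^2$. For $r\geq1$,
\begin{equation}\label{rho}
1-\rho^2\lesssim r^{-2},\qquad \rho'\lesssim r^{-3},\qquad |\rho''|\lesssim r^{-2},
\end{equation}
where the last bound follows from the first two and \eqref{profile}. In particular $\rho'\lesssim\rho/r$ on $(0,\infty)$. Also $\mu\sim r^{2n+1}$ for $r\leq1$, and $\mu\sim r$ for $r\geq1$. All derivatives of $V$ are bounded, by elliptic regularity.

\subsection{Weighted inequalities}

\begin{lem}\label{lem:core}
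Let $L\geq2$ and $f\in H^1_{loc}((0,L])$. Then $\rho|f'|\lesssim|\nabla(Vf)|$ pointwise, and
\begin{equation}\label{core}
\|Vf\|_{L^\infty(B_L)}^2+\|Vf\|_{H^1(B_L)}^2\leq C_L\Big(\int_0^L|f'|^2\mu+|f(1)|^2\Big).
\end{equation}
\end{lem}

\begin{proof}
We have $|\nabla(Vf)|^2=|(\rho f)'|^2+n^2\rho^2|f|^2/r^2$. Since $\rho'\lesssim\rho/r$, this is comparable to $\rho^2(|f'|^2+|f|^2/r^2)$, which gives the first claim.

Estimate \eqref{core} is clear on $[1,L]$. For $r<1$, the Cauchy--Schwarz inequality and $\int_r^1\mu^{-1}\lesssim r^{-2n}$ give $\rho^2|f(r)-f(1)|^2\lesssim\int_0^1|f'|^2\mu$. The $H^1$ bound follows from Hardy's inequality
\[
\int_0^1r^{2n-1}|f-f(1)|^2\leq n^{-2}\int_0^1r^{2n+1}|f'|^2.\qedhere
\]
\end{proof}

For $\psi=Vz\in\EV$, define the excess mass $m$ and its rescaled version $N$ by
\begin{equation}\label{mN}
m(r)=\int_0^r\eta\,\mu\,ds=\int_0^r(|\psi|^2-\rho^2)\,s\,ds,\qquad N=\frac m{\sqrt r}.
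\end{equation}
Note that
\begin{equation}\label{etaN}
\mu\rho^2\eta^2=\frac{m_r^2}r=\Big(N_r+\frac N{2r}\Big)^2 .
\end{equation}

\begin{lem}\label{lem:far}
Let $\psi\in\EV$ and $\delta^2=\E[\psi]$. Then $\big||z|-1\big|\lesssim\delta r^{-1/2}$ for $r\geq1$. Moreover,
\[
\|\psi\|_{L^\infty}\lesssim1+\delta,\qquad |m|\leq\delta r,\qquad \int\Big(N_r^2+\frac{N^2}{r^2}\Big)\lesssim\delta^2 .
\]
\end{lem}

\begin{proof}
Let $R=|z|$, so that $|R-1|\leq|\eta|$ and $|R_r|\leq|z_r|$. For $r\geq1$,
\[
(R(r)-1)^2\leq2\int_r^\infty|R-1||R_r|\lesssim\delta^2/r .
\]
Together with \eqref{core}, this bounds $\psi$. By \eqref{etaN}, $\int m_r^2/r\leq2\delta^2$. The remaining bounds follow from the Cauchy--Schwarz inequality and from Hardy's inequality $\int m^2/r^3\leq\int m_r^2/r$.
\end{proof}

\subsection{Well-posedness}
The next result is standard, see \cite{BS,GPS}. A short proof in the equivariant class is given in Appendix \ref{app}.

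\begin{prop}\label{prop:WP}
Let $\psi^{in}\in\EV$. There is a smooth $U\in\EV$ such that $\psi^{in}\in U+H_n^1$ and the following holds. Equation \eqref{GP} is globally well posed in $U+H^1_n$, and $\E$ is conserved. If the datum belongs to $U+H^k_n$ for all $k$, then $\psi-U\in C^\infty(\R;H^k_n)$ for all $k$. In that case $z_r$, $\eta$ and all their derivatives are continuous in time with values in $L^2((1,\infty),r\,dr)$.
\end{prop}

We call solutions of the last type \emph{smooth}. Their data are dense in $U+H^1_n$.

\section{Orbital stability}\label{sec:orb}

\begin{proof}[Proof of Theorem \ref{thm:orb}]
The first part is Proposition \ref{prop:WP}. Fix $g\in C_c^\infty((1,2))$ with $g\geq0$ and $\int g\mu=1$. Let $Z(t)=\int gz\mu$, which is of class $C^1$ by \eqref{eq:z}. On $[1,2]$ one has
\[
|z-Z|+\big||z|-1\big|\lesssim\E_2^{1/2}.
\]
Hence $\big||Z|-1\big|\lesssim\E_2^{1/2}\leq\delta$. For $\delta_0$ small we can write $Z=|Z|e^{i\gamma}$ with $\gamma\in C^1(\R)$. Set
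\begin{equation}\label{dec}
z=e^{i\gamma}(1+y),\qquad y=a+ib,\qquad\text{so that}\qquad \ve=Vy,\qquad \int gb\,\mu=0 .
\end{equation}
On $[1,2]$ we have $|y|\leq|z-Z|+\big||Z|-1\big|\lesssim\E_2^{1/2}$. Since $|y_r|=|z_r|$, estimate \eqref{OS} follows from \eqref{core} with $f=y$.
\end{proof}

We record the equations for the perturbation. From \eqref{eq:z} and $\eta=2a+|y|^2$,
\begin{equation}\label{eq:y}
iy_t+\D y-2\rho^2a=\dot\gamma+\F,\qquad \F=\dot\gamma y+\rho^2(|y|^2+\eta y).
\end{equation}
Integrate the real part of \eqref{eq:y} against $g\mu$ and use \eqref{dec}. This gives
\[
\dot\gamma\Big(1+\int ga\mu\Big)=\int\big(a\,\D g-g\rho^2\eta(1+a)\big)\mu ,
\]
and therefore
\begin{equation}\label{gamma}
|\dot\gamma|\lesssim\|\ve\|_{L^2(B_2)}.
\end{equation}
Since $\rho|\F|\leq|\dot\gamma||\ve|+3|\ve|^2+|\ve|^3$, estimates \eqref{OS} and \eqref{gamma} yield
\begin{equation}\label{F}
\int_0^L|\F|^2\mu\leq C_L\delta^2\,\E_L,\qquad L\geq2 .
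\end{equation}
Finally, $\psi$ is bounded by Lemma \ref{lem:far}. Hence, on $\R^2$,
\begin{equation}\label{eq:eps}
i\ve_t+\Delta\ve=G,\qquad |G|\lesssim|\dot\gamma|+|\ve|,\qquad \rho^2|\eta|\lesssim|\ve| .
\end{equation}

\section{Asymptotic stability: first estimates}\label{sec:first}

In this section and the next one, $\psi$ is a smooth solution satisfying \eqref{delta}. For a radius $r_0\geq1$, to be fixed below, set
\[
\ell(t)=\int_0^{4r_0}|y|^2\mu=\frac1{2\pi}\|\ve(t)\|_{L^2(B_{4r_0})}^2 .
\]

\begin{prop}\label{prop:first}
There are $r_0\geq1$, $C_1>0$ and $\delta_1>0$ such that, if $\delta\leq\delta_1$, then for all $A\geq1$ and $T>0$,
\begin{equation}\label{first}
\int_{-T}^T\E_A\,dt\leq C_1A\delta^2+C_1\int_{-T}^T\ell\,dt .
\end{equation}
\end{prop}

The proof combines two virial functionals, one outside the core and one inside.

\subsection{A virial identity outside the core}
By Lemma \ref{lem:far}, if $\delta$ is small then $\frac12\leq|z|^2\leq2$ for $r\geq1$. In this region write $z=Re^{i\Theta}$ and $u=\Theta_r$. Then $|z_r|^2=R_r^2+R^2u^2$, and
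\begin{equation}\label{small}
|\eta|\lesssim\delta r^{-1/2},\qquad |m|\lesssim\delta\mu,\qquad u^2+R_r^2+\eta^2\lesssim\ee\qquad(r\geq1).
\end{equation}
Equation \eqref{eq:z} gives $(\mu\eta)_t=-2(\mu\im(\bar zz_r))_r$, and the flux vanishes at $r=0$. Thus, for $r\geq1$,
\begin{equation}\label{hydro}
m_t=-2\mu R^2u,\qquad u_t=-P_r,\qquad P=u^2+\rho^2\eta-\frac{\D R}R .
\end{equation}

Let $W(r)$ be a smooth weight that vanishes on $[0,1]$ and is bounded together with its derivatives. Set
\[
h=\frac W{2r},\qquad k=\frac{2W\rho'}{\rho},\qquad\text{so that}\qquad W\nu=2h+k .
\]
Define
\begin{equation}\label{I}
\I_W(t)=\int W\sqrt r\,uN_r=\int uX,\qquad X=Wm_r-hm .
\end{equation}
By Lemma \ref{lem:far},
\begin{equation}\label{Ibound}
|\I_W|\lesssim\|W\|_{L^\infty}\delta^2 .
\end{equation}

\begin{lem}\label{lem:id}
One has
\begin{equation}\label{id}
\begin{aligned}
\frac d{dt}\I_W={}&\int W'\Big(\mu u^2+3\mu R_r^2+\frac12N_r^2\Big)+\frac38\int\frac{2W-rW'}{r^3}N^2\\
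&+\int\mu\big(\alpha_1u^2+\alpha_2R_r^2\big)+\int\Big(\mu(W''+k')\eta-(h''-\nu h')m\Big)\frac{R_r}R,
\end{aligned}
\end{equation}
where
\[
\alpha_1=-k+(2W'+h)\eta-\frac{h'm}\mu,\qquad \alpha_2=k-\frac1{R^2}\Big((W'+h+k)\eta-\frac{h'm}\mu\Big).
\]
\end{lem}

\begin{proof}
By \eqref{hydro}, $\frac d{dt}\I_W=\int uX_t-\int XP_r$. All boundary terms below are integrable at infinity, by Proposition \ref{prop:WP} and Lemma \ref{lem:far}, so they do not contribute. We treat the three parts of $P$ in turn.

\medskip\noindent
\emph{Kinetic terms.} Using \eqref{hydro} and $m_r=\mu\eta$,
\[
\int uX_t=\int\mu R^2\big(2(W'+h)u^2+W(u^2)_r\big),
\]
and
\[
-\int X(u^2)_r=-\int W\mu\eta\,(u^2)_r-\int(h'm+h\mu\eta)u^2 .
\]
Since $R^2-\eta=1$, the two terms containing $(u^2)_r$ add up to
\[
\int\mu W(u^2)_r=-\int\mu(W'+2h+k)u^2 .
\]
The total is $\int\mu(W'+\alpha_1)u^2$.

\medskip\noindent
\emph{Pressure term.} We have $X=W\sqrt r\,N_r$ and $\rho^2\eta=m_r/r$. Hence $(\rho^2\eta)_r=r^{-1/2}\big(N_{rr}-\frac3{4r^2}N\big)$, and
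\[
-\int X(\rho^2\eta)_r=\frac12\int W'N_r^2-\frac38\int\Big(\frac W{r^2}\Big)'N^2 .
\]

\noindent
\emph{Dispersive term.} Let $q=W'+h+k$, so that $X_r=\mu(2WRR_r+q\eta)-h'm$. Then
\[
\int X\Big(\frac{\D R}R\Big)_r=-\int X_r\frac{(\mu R_r)_r}{\mu R}=T_1+T_2+T_3 .
\]
Using $(\eta/R)_r=(2-\eta R^{-2})R_r$ and integrating by parts, we find
\[
\begin{aligned}
T_1&=-2\int WR_r(\mu R_r)_r=\int\mu(W'-2h-k)R_r^2,\\
T_2&=-\int q\frac\eta R(\mu R_r)_r=\int\mu q\Big(2-\frac\eta{R^2}\Big)R_r^2+\int\mu q'\eta\frac{R_r}R,\\
T_3&=\int\frac{h'm}{\mu R}(\mu R_r)_r=\int h'm\frac{R_r^2}{R^2}-\int\big(\mu h'\eta+(h''-\nu h')m\big)\frac{R_r}R .
\end{aligned}
\]
The coefficients of $\mu R_r^2$ add up to $3W'+\alpha_2$, and $q'-h'=W''+k'$. This proves \eqref{id}.
\end{proof}

\subsection{Control of the error terms}
We say that a smooth function $\varphi$ on $[0,\infty)$ is \emph{$K$-admissible} if it is bounded with bounded derivatives, nondecreasing and concave, and if
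\[
\varphi(0)=0,\qquad r^2|\varphi''|\leq K\varphi .
\]
In particular $0\leq r\varphi'\leq\varphi$. For $r\geq1$, set
\[
\Q_\varphi=\varphi'\Big(\mu u^2+3\mu R_r^2+\frac12N_r^2\Big)+\frac{\varphi}{4r^3}N^2 .
\]
By \eqref{etaN}, $\frac12\mu\rho^2\eta^2\leq N_r^2+\frac{N^2}{4r^2}$. Since $R^2\leq2$, it follows that
\begin{equation}\label{Qe}
\Q_\varphi\geq\frac12\varphi'\,\ee\,\mu .
\end{equation}
We cut off the core with $\zeta(r)=1-\chi(r/r_0)$.

\begin{lem}\label{lem:ext}
Let $\delta$ be small enough, depending only on $n$. For every $r_0\geq1$ and every $K$-admissible $\varphi$,
\begin{equation}\label{ext}
\frac d{dt}\I_{\zeta\varphi}\geq\int\zeta\Q_\varphi-C_K\big(\delta+r_0^{-1/2}\big)\int\zeta\frac{\varphi}{r^{3/2}}\,\ee\,\mu-C_{r_0}\varphi(2r_0)\big(\ell+\ell^{1/2}\E_{2r_0}^{1/2}\big).
\end{equation}
The constant $C_K$ does not depend on $r_0$.
\end{lem}

\begin{proof}
The integrand in \eqref{id} is linear in $(W,W',W'')$. For $W=\zeta\varphi$, it equals $\zeta$ times the integrand for $\varphi$, plus terms containing $\zeta'$ or $\zeta''$.

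\medskip\noindent
\emph{Terms without derivatives of $\zeta$.} Here $h$, $k$ and $\alpha_j$ are computed from $\varphi$, and $r\geq r_0$. The coefficient of $N^2$ is at least $\frac38\varphi r^{-3}$. By \eqref{rho} and admissibility,
\[
h\lesssim\frac\varphi r,\qquad |h'|\lesssim\frac\varphi{r^2},\qquad k\lesssim\frac\varphi{r^3},\qquad |\varphi''+k'|\leq C_K\frac\varphi{r^2},\qquad |h''-\nu h'|\leq C_K\frac\varphi{r^3}.
\]
With \eqref{small}, these bounds give
\[
|\alpha_1|+|\alpha_2|\lesssim(\delta+r^{-3/2})\frac{\varphi}{r^{3/2}},\qquad \Big|\mu(\varphi''+k')\eta\frac{R_r}R\Big|\leq C_K\frac\varphi{r^2}\,\ee\,\mu .
\]
Since $m=\sqrt rN$, we also have
\[
\Big|(h''-\nu h')m\frac{R_r}R\Big|\leq\frac\varphi{8r^3}N^2+C_K\frac\varphi{r^3}\,\ee\,\mu .
\]
This accounts for the first two terms on the right of \eqref{ext}.

\medskip\noindent
\emph{Terms with derivatives of $\zeta$.} They are supported in $[r_0,2r_0]$. By \eqref{small}, those containing $u^2$, $R_r^2$ or $N_r^2$ add up to
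\[
\zeta'\varphi\Big((1+O(\delta))\mu u^2+(3+O(\delta))\mu R_r^2+\frac12N_r^2\Big)\geq0 .
\]
The others are bounded by $C_{r_0}\varphi(2r_0)\big(m^2+(|\eta|+|m|)|R_r|\big)$. On $[r_0,2r_0]$, \eqref{mN} and \eqref{eq:eps} give $|\eta|\lesssim|y|$ and $|m|\leq C_{r_0}\ell^{1/2}$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{A virial estimate in the core}
Near the origin $z$ may vanish, so we work with $\ve$. Set
\[
\J(t)=\im\int_{\R^2}\bar\ve\;Y\cdot\nabla\ve\,dx,\qquad Y(x)=x\,\chi\Big(\frac{|x|}{2r_0}\Big).
\]

\begin{lem}\label{lem:J}
There are $c,C>0$, depending on $r_0$, such that $|\J|\leq C\delta^2$ and
\begin{equation}\label{J}
\frac d{dt}\J\geq c\,\E_{2r_0}-C\int_{2r_0}^{4r_0}\ee\,\mu-C\ell .
\end{equation}
\end{lem}

\begin{proof}
The bound on $\J$ follows from \eqref{OS}. By \eqref{eq:eps},
\[
\frac d{dt}\J=\int_{\R^2}\Big(2\sum_{j,l}\partial_jY_l\re(\partial_j\bar\ve\,\partial_l\ve)-\frac12(\Delta\dv Y)|\ve|^2+\re\big(\bar G\,(2Y\cdot\nabla\ve+\ve\dv Y)\big)\Big)dx .
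\]
We have $Y=x$ on $B_{2r_0}$, and $\|G\|_{L^2(B_{4r_0})}\leq C\ell^{1/2}$ by \eqref{gamma}. Hence
\[
\frac d{dt}\J\geq\int_{B_{2r_0}}|\nabla\ve|^2dx-C\int_{B_{4r_0}\setminus B_{2r_0}}|\nabla\ve|^2dx-C\ell .
\]
On $B_{2r_0}$ we use $\rho|z_r|\lesssim|\nabla\ve|$, from Lemma \ref{lem:core}, and $\rho^2|\eta|\lesssim|\ve|$. On the annulus we use $|\nabla\ve|\lesssim|z_r|+|y|$. This gives \eqref{J}.
\end{proof}

\subsection{End of proof of Proposition \ref{prop:first}}
For $A\geq1$, let
\[
\varphi_A(r)=2A\big(1-(1+r/A)^{-1/2}\big),\qquad \varphi_A'(r)=(1+r/A)^{-3/2}.
\]
This weight is $\frac32$-admissible, and $\varphi_A\leq\min(r,2A)$. Considering separately $r\leq A$ and $r\geq A$, we obtain
\[
r^{-3/2}\varphi_A\leq6\,\varphi_A'\qquad(r\geq1).
\]
We now fix $r_0$ large and then $\delta_1$ small, so that $6C_{3/2}(\delta_1+r_0^{-1/2})\leq\frac14$. Both are independent of $A$. By \eqref{Qe} and \eqref{ext},
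\[
\frac d{dt}\I_{\zeta\varphi_A}\geq\frac14\int_{2r_0}^\infty\varphi_A'\,\ee\,\mu-C\big(\ell+\ell^{1/2}\E_{2r_0}^{1/2}\big).
\]
On $[2r_0,4r_0]$ one has $\varphi_A'\geq(1+4r_0)^{-3/2}$. We may therefore add \eqref{J} with a small factor $\kappa>0$, independent of $A$, and use Young's inequality. This gives
\[
\frac d{dt}\big(\I_{\zeta\varphi_A}+\kappa\J\big)\geq\frac18\int_{2r_0}^\infty\varphi_A'\,\ee\,\mu+\frac{\kappa c}2\E_{2r_0}-C\ell\geq c'\E_A-C\ell,
\]
where we used $\varphi_A'\geq2^{-3/2}$ on $[0,A]$. By \eqref{Ibound} and Lemma \ref{lem:J}, the functional is bounded by $CA\delta^2$. Integration in time gives \eqref{first}. \qed

\section{Duality and control of the local term}\label{sec:dual}

The radius $r_0$ is now fixed. This section proves the following estimate.

\begin{prop}\label{prop:second}
For each $\sigma>0$ there are $B\geq4r_0$, $C_\sigma>0$ and $\delta_\sigma>0$ such that, if $\delta\leq\delta_\sigma$, then for all $T>0$,
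\begin{equation}\label{second}
\int_{-T}^T\ell\,dt\leq3\sigma\int_{-T}^T\E_B\,dt+C_\sigma\delta^2 .
\end{equation}
\end{prop}

\subsection{The transformed problem}
We take the imaginary part of \eqref{eq:y}, and the derivative in $r$ of its real part. The linear term $\dot\gamma$ drops out, and we obtain a system for $(a,b_r)$:
\begin{equation}\label{dual}
a_t=-\frac1\mu(\mu b_r)_r+\im\F,\qquad (b_r)_t=\big(\D a-2\rho^2a-\re\F\big)_r .
\end{equation}
No information is lost, since $b$ is recovered from $b_r$ by \eqref{dec}. We first study the time-harmonic solutions of the linear part.

\begin{lem}\label{lem:rigid}
Let $\omega\in\R$. Let $a\in H^1_{loc}(0,\infty)$ and $v\in L^2_{loc}(0,\infty)$ be complex-valued, with
\begin{equation}\label{finite}
\int\big(|a'|^2+\rho^2|a|^2+|v|^2\big)\mu<\infty .
\end{equation}
Assume that, in the sense of distributions on $(0,\infty)$,
\[
i\omega a=-\frac1\mu(\mu v)',\qquad i\omega v=(\D a-2\rho^2a)' .
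\]
Then $a=v=0$.
\end{lem}

\begin{proof}
The functions $a$ and $v$ are smooth, since they solve a linear differential system with smooth coefficients. We shall use Levinson's theorem \cite[Ch.~3, Thm.~8.1]{CL}: if a constant matrix $M$ has simple eigenvalues $\lambda_j$ with eigenvectors $p_j$, and $E\in L^1(1,\infty)$, then $S'=(M+E(r))S$ has a basis of solutions of the form $e^{\lambda_jr}(p_j+o(1))$ as $r\to\infty$.

\medskip\noindent
\emph{Case $\omega\neq0$.} Set $\beta=(\D a-2\rho^2a)/|\omega|$. Then $\beta'=i\operatorname{sgn}(\omega)v$, and
\begin{equation}\label{coop}
\D a=2\rho^2a+|\omega|\beta,\qquad \D\beta=|\omega|a .
\end{equation}
The coefficients are real, so we may assume that $a$ and $\beta$ are real. Let $S=\sqrt\mu\,(a,\beta)^T$. By \eqref{rho}, both $(\sqrt\mu)''/\sqrt\mu$ and $1-\rho^2$ are $O(r^{-2})$. Hence
\[
S''=\left(\begin{pmatrix}2&|\omega|\\|\omega|&0\end{pmatrix}+O(r^{-2})\right)S .
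\]
The constant matrix has eigenvalues $\lambda_\pm=1\pm\sqrt{1+\omega^2}$, with $\lambda_-<0<\lambda_+$, and eigenvectors $(\lambda_\pm,|\omega|)^T$. Levinson's theorem, applied to $(S,S')$, gives one growing, one decaying and two oscillating solutions. By \eqref{finite}, the first component of $S$ is in $L^2(1,\infty)$. This excludes the growing and the oscillating solutions. Thus, for some $c\in\R$,
\[
S=c\,e^{-\sqrt{\lambda_+}\,r}\big((\lambda_+,|\omega|)^T+o(1)\big),\qquad S'=-c\sqrt{\lambda_+}\,e^{-\sqrt{\lambda_+}\,r}\big((\lambda_+,|\omega|)^T+o(1)\big).
\]
If $c=0$, then $S\equiv0$ and we are done. Otherwise we may take $c>0$. Then there is $r_1$ such that, for $r\geq r_1$,
\begin{equation}\label{signs}
a>0,\qquad\beta>0,\qquad a'<0,\qquad\beta'<0 .
\end{equation}
On any interval $(r_*,r_1]$ where \eqref{signs} holds, $\mu a'$ and $\mu\beta'$ are increasing, by \eqref{coop}. On such an interval we therefore have
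\[
a\geq a(r_1),\qquad\beta\geq\beta(r_1),\qquad\mu a'\leq(\mu a')(r_1)<0,\qquad\mu\beta'\leq(\mu\beta')(r_1)<0 .
\]
By continuity, \eqref{signs} and these bounds hold on all of $(0,r_1]$. It follows that
\[
\int_0^{r_1}(a')^2\mu\gtrsim\int_0^{r_1}\mu^{-1}=\infty,
\]
which contradicts \eqref{finite}.

\medskip\noindent
\emph{Case $\omega=0$.} Now $\mu v$ is constant. Since $\int_0^1\mu^{-1}=\infty$, \eqref{finite} gives $v=0$. Also $\D a-2\rho^2a=\lambda$ is constant. Testing this equation against $\mu\,g(\cdot-L)$ and using \eqref{finite}, we get $|\lambda|L\lesssim L^{1/2}$ for large $L$. Thus $\lambda=0$ and $\D a=2\rho^2a$. We may assume that $a$ is real, and $S=\sqrt\mu\,a$ solves $S''=(2+O(r^{-2}))S$. If $a\not\equiv0$, then after a change of sign $a>0>a'$ for large $r$. The previous argument, applied to $a$ alone, gives a contradiction.
\end{proof}

\subsection{A coercivity estimate at fixed frequency}
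For complex-valued $a$ and $b$, set
\[
\|(a,b)\|_B^2=\int_0^B\big(|a'|^2+|b'|^2+\rho^2|a|^2\big)\mu .
\]

\begin{lem}\label{lem:coer}
For each $\sigma>0$ there is $B\geq4r_0$ with the following property. Let $\omega\in\R$, $\|(a,b)\|_B<\infty$, $\int gb\mu=0$ and $F_1,F_2\in L^2((0,B),\mu\,dr)$. Assume that
\begin{equation}\label{freq}
i\omega a=-\D b+F_1,\qquad i\omega b'=(\D a-2\rho^2a+F_2)'
\end{equation}
in the sense of distributions on $(0,B)$. Then
\begin{equation}\label{coer}
\int_0^{4r_0}\big(|a|^2+|b|^2\big)\mu\leq\sigma\|(a,b)\|_B^2+B\int_0^B\big(|F_1|^2+|F_2|^2\big)\mu .
\end{equation}
\end{lem}

\begin{proof}
Suppose that the statement fails for every large integer $B=j$. We obtain $\omega_j$, $(a_j,b_j)$ and $(F_{1,j},F_{2,j})$ satisfying \eqref{freq} on $(0,j)$, with $\int gb_j\mu=0$ and
\[
\int_0^{4r_0}\big(|a_j|^2+|b_j|^2\big)\mu=1,\qquad\|(a_j,b_j)\|_j^2\leq\frac1\sigma,\qquad\int_0^j\big(|F_{1,j}|^2+|F_{2,j}|^2\big)\mu\leq\frac1j .
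\]
The orthogonality condition shows that $(a_j,b_j)$ is bounded in $H^1_{loc}(0,\infty)$. Along a subsequence, it converges to some $(a,b)$, weakly in $H^1_{loc}(0,\infty)$ and locally uniformly on $(0,\infty)$. By \eqref{core}, $\rho(|a_j|+|b_j|)$ is uniformly bounded on $(0,4r_0)$. Dominated convergence and lower semicontinuity then give
\begin{equation}\label{limit}
\int_0^{4r_0}\big(|a|^2+|b|^2\big)\mu=1,\qquad\int gb\mu=0,\qquad\int\big(|a'|^2+|b'|^2+\rho^2|a|^2\big)\mu\leq\frac1\sigma .
\end{equation}
If $|\omega_j|\to\infty$ along a subsequence, we divide \eqref{freq} by $\omega_j$ and pass to the limit. This gives $a=b'=0$. Otherwise we may assume $\omega_j\to\omega$. Then $(a,b')$ satisfies the hypotheses of Lemma \ref{lem:rigid}, and again $a=b'=0$. In both cases $b=0$ by orthogonality, which contradicts \eqref{limit}.
\end{proof}

\subsection{End of proof of Proposition \ref{prop:second}}
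Let $B$ be given by Lemma \ref{lem:coer}. Choose $\tau\in C_c^\infty(\R)$ supported in $[-T-1,T+1]$, with $0\leq\tau\leq1$, $|\tau'|\leq2$ and $\tau=1$ on $[-T,T]$. By \eqref{dual}, the Fourier transform in time of $(\tau a,\tau b)$ satisfies \eqref{freq} at each frequency $\omega$. The sources $F_1$ and $F_2$ are the Fourier transforms of
\[
\tau\im\F+\tau'a\qquad\text{and}\qquad-\tau\re\F+\tau'b .
\]
The orthogonality condition in \eqref{dec} is preserved by this operation. We apply \eqref{coer}, integrate in $\omega$ and use Plancherel's theorem:
\[
\int_{-T}^T\ell\,dt\leq\sigma\int_\R\tau^2\|(a,b)\|_B^2\,dt+2B\int_\R\int_0^B\big(\tau^2|\F|^2+(\tau')^2|y|^2\big)\mu\,dr\,dt .
\]
From $2a=\eta-|y|^2$ we get $a^2\leq\frac12\eta^2+\frac12|y|^4$. Since $\rho^2|y|^4\mu=r|\ve|^4$, estimate \eqref{OS} gives
\[
\|(a,b)\|_B^2\leq\E_B+C_B\E_B^2\leq2\E_B
\]
when $\delta$ is small in terms of $B$. We use \eqref{F} for the term in $\F$. The two time intervals $T\leq|t|\leq T+1$ contribute at most $C_\sigma\delta^2$, by \eqref{OS}. Therefore
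\[
\int_{-T}^T\ell\,dt\leq(2\sigma+C_B\delta^2)\int_{-T}^T\E_B\,dt+C_\sigma\delta^2 .
\]
Taking $\delta_\sigma$ small proves \eqref{second}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:end}

Fix $\sigma=1/(6C_1)$, and let $B$ and $\delta_\sigma$ be as in Proposition \ref{prop:second}. Set $\delta_*=\frac12\min(\delta_0,\delta_1,\delta_\sigma)$. In the first two steps, $\psi$ is a smooth solution with $\delta\leq2\delta_*$.

\medskip\noindent
{\bf Integrated decay.} Inserting \eqref{first}, with $A=B$, into \eqref{second} gives
\[
\int_{-T}^T\ell\,dt\leq\frac12\int_{-T}^T\ell\,dt+C\delta^2 .
\]
Hence $\int_\R\ell\,dt\leq C\delta^2$. Using \eqref{first} again, we obtain for all $A\geq1$
\begin{equation}\label{LED2}
\int_\R\E_A\,dt\leq CA\delta^2 .
\end{equation}
A dyadic summation then yields
\begin{equation}\label{LED3}
\int_\R\int(1+r)^{-3/2}\,\ee\,\mu\,dr\,dt\leq C\delta^2 .
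\end{equation}

\noindent
{\bf The sound cone.} By the symmetry $z(t)\mapsto\bar z(-t)$, it suffices to consider $t\geq1$. Let $0<c<c_1<\sqrt2$. Choose a smooth concave function $\Phi$ such that $\Phi(s)=s$ on $[0,c]$ and $\Phi$ is constant on $[c_1,\infty)$. The weight $\varphi(t,r)=\Phi(r/t)$ is $K$-admissible, with $K$ independent of $t$. Moreover,
\[
0\leq\varphi\leq c_1,\qquad 0\leq\varphi_r\leq1,\qquad|\varphi_t|\leq c_1\varphi_r .
\]
The time dependence of the weight adds the term $\int\zeta\varphi_t\sqrt r\,uN_r$ to the derivative of $\I_{\zeta\varphi}$. Since $r-\mu\lesssim r^{-2}\mu$ for $r\geq1$,
\[
|\varphi_t\sqrt r\,uN_r|\leq\frac{c_1}{\sqrt2}\,\varphi_r\Big(ru^2+\frac12N_r^2\Big)\leq\frac{c_1}{\sqrt2}\,\Q_\varphi+Cr^{-2}\,\ee\,\mu .
\]
By \eqref{ext}, and since $\ell\lesssim\E_{4r_0}$,
\[
\frac d{dt}\I_{\zeta\varphi}\geq\Big(1-\frac{c_1}{\sqrt2}\Big)\int\zeta\Q_\varphi-C_c\int(1+r)^{-3/2}\,\ee\,\mu .
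\]
We have $\varphi_r=1/t$ for $r\leq ct$. So \eqref{Qe} gives $\int\zeta\Q_\varphi\geq\frac1{2t}(\E_{ct}-\E_{2r_0})$. Integrating in time and using \eqref{Ibound}, \eqref{LED2} and \eqref{LED3}, we obtain \eqref{cone}.

\medskip\noindent
{\bf General data.} Let $\psi^{in}\in\EV$ with $\delta\leq\delta_*$. By Proposition \ref{prop:WP}, there are smooth solutions $\psi_j$ such that $\psi_j-\psi\to0$ in $C([-T,T];H^1)$ for every $T$. Their global and local energies converge to those of $\psi$, uniformly on bounded time intervals. Thus \eqref{LED2} and \eqref{cone} hold for $\psi$. By \eqref{OS} and \eqref{gamma}, $\dot\gamma^2\lesssim\E_2$. This proves (1) and (3).

\medskip\noindent
{\bf Convergence.} For $L\geq2$, let
\[
\mathcal M_L(t)=\int_{\R^2}\chi(|x|/L)\,|\ve|^2\,dx .
\]
By \eqref{eq:eps}, $\ve$ is continuous in time with values in $H^1_{loc}$, and of class $C^1$ with values in $H^{-1}_{loc}$. Differentiating, and using \eqref{gamma} and \eqref{OS}, we get
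\[
\mathcal M_L+|\dot{\mathcal M}_L|\leq C_L\|\ve\|_{H^1(B_{2L})}^2\leq C_L\,\E_{2L}.
\]
The right-hand side is integrable on $\R$, by \eqref{LED2}. Therefore $\mathcal M_L(t)\to0$ as $t\to\pm\infty$. In other words, $\ve(t)\to0$ in $L^2_{loc}$, and so $\dot\gamma(t)\to0$ by \eqref{gamma}.

The bounds \eqref{OS} now give weak convergence in $H^1_{loc}$, and strong convergence in $H^s_{loc}$ for $s<1$ and in $L^q_{loc}$ for $q<\infty$. Uniform convergence on annuli follows from the one-dimensional Sobolev inequality. Finally, for $q>2$, \eqref{small} gives
\[
\int_{|x|>L}\big||\psi|^2-|V|^2\big|^q\,dx\lesssim\big(\delta L^{-1/2}\big)^{q-2}\delta^2,
\]
uniformly in time. Together with the local convergence, this proves (2) and completes the proof of Theorem \ref{thm:main}. \qed

\appendix
\section{Proof of Proposition \ref{prop:WP}}\label{app}

Let $\psi^{in}=Vz$. Define $z_1=z$ on $[1,\infty)$ and $z_1=z(1)$ on $(-\infty,1]$. Let $\tilde z$ be the convolution of $z_1$ with a smooth mollifier supported in $[-\frac12,\frac12]$. Then $\tilde z$ is bounded and is constant near $r=0$. The functions $\tilde z-z_1$, $|\tilde z|^2-1$ and $\tilde z^{(k)}$, $k\geq1$, belong to $L^2(r\,dr)$.

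Set $U=V\tilde z$. All derivatives of $U$ are bounded, and $\psi^{in}-U\in H^1_n$ by Lemma \ref{lem:core}. Moreover,
\[
F_0:=\Delta U+(1-|U|^2)U=V\big(\D\tilde z-\rho^2(|\tilde z|^2-1)\tilde z\big)\in H^k_n\quad\text{for all }k .
\]
For $\psi=U+v$, equation \eqref{GP} becomes
\[
iv_t+\Delta v=-F_0+\mathcal G(v).
\]
Here $\mathcal G$ is a polynomial in $(v,\bar v)$ with no constant term. Its coefficients are bounded together with all their derivatives, and it preserves equivariance. Since $n\geq1$,
\[
\|v\|_{L^\infty}^2\leq2\int|v||v_r|\lesssim\|v/r\|_{L^2(\R^2)}\|v_r\|_{L^2(\R^2)}\lesssim\|v\|_{H^1}^2\qquad(v\in H^1_n).
\]
Consequently, for every $k\geq1$, the map $\mathcal G$ is locally Lipschitz on $H^k_n$, and
\begin{equation}\label{tame}
\|\mathcal G(v)\|_{H^k}\leq C_k\big(1+\|v\|_{L^\infty}^2\big)\|v\|_{H^k}.
\end{equation}
Picard iteration in Duhamel's formula gives local existence, uniqueness and continuous dependence in $H^1_n$. Persistence of regularity follows from \eqref{tame}.

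For smooth solutions, \eqref{eq:z} gives
\[
\frac d{dt}\E=2\re\int\bar z_t(-\D z+\rho^2\eta z)\mu=2\re\int i|z_t|^2\mu=0 .
\]
The energy is continuous on $U+H^1_n$, because $\rho'\lesssim\rho/r$ and $\rho^2\eta=|U+v|^2-\rho^2$. It is therefore conserved by all solutions. By Lemma \ref{lem:far}, $\|v\|_{L^\infty}$ remains bounded. Then \eqref{tame} and Gr\"onwall's inequality show that the solution is global. The statement on $z_r$ and $\eta$ follows from $z=\tilde z+v/V$. \qed

\end{document}
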